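# Entire solutions of polynomial growth for the critical special Lagrangian equation and the Hessian equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $2\le k<n$ we construct smooth, non-polynomial, admissible entire solutions of $\sigma_k(D^2u)=1$ on $\mathbb R^n$ with polynomial growth. Thus the Jörgens–Calabi–Pogorelov theorem holds for $\sigma_k$ only when $k=n$. We construct such solutions also for the special Lagrangian equation with critical phase, in every dimension $n\ge3$, and determine their asymptotics.

## 1. Introduction

Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $D^2u$, let $\sigma_k$ be their elementary symmetric functions ($\sigma_0=1$), and let $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$. We consider entire solutions of
$$\sum_i\arctan\lambda_i=\Theta \tag{SL}$$
and of
$$\sigma_k(D^2u)=1,\qquad D^2u\in\Gamma_k. \tag{H}$$

**Known results for (SL).** Yuan [Y] proved that entire solutions are quadratic when $|\Theta|>(n-2)\pi/2$, and conjectured that this fails at the critical phase $(n-2)\pi/2$. At that phase, solutions of quadratic growth are quadratic [WY]. Warren [W] found a solution of exponential growth for $n=3$, where the equation is $\sigma_2=1$. Li [L] recently proved that non-polynomial solutions exist for $n\ge4$. That theorem gives no growth rate.

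**Known results for (H).** Entire solutions are quadratic if $k=n$ (Jörgens, Calabi, Pogorelov), if $u$ is convex [ZZ], or if $k\geq 2$ and $u\ge b|x|^2-B$ with $b>0$ [HJ]. Warren [W] found solutions of exponential growth for $n\ge2k-1$. He left open the range $k<n<2k-1$, beginning with $\sigma_3=1$ on $\mathbb R^4$.

To my knowledge that range has remained open. Moreover, no non-quadratic solution was known to have polynomial growth, either for (H) with $k\ge2$ or for critical (SL) with $n\ge3$. We settle both questions.

**Theorem 1.** *Let $n\ge3$. There are $d=d(n)>2$ and a non-polynomial function $U\in C^{1,1}_{\rm loc}(\mathbb R^n)$, positively homogeneous of degree $d$, with the following property. Each of the equations*
$$\sum_i\arctan\lambda_i=\frac{(n-2)\pi}{2},\qquad\qquad \frac{\sigma_{n-1}}{\sigma_l}(D^2u)=1\quad(0\le l\le n-2)$$
*has a solution $u\in C^\infty(\mathbb R^n)$ with $D^2u\in\Gamma_{n-1}$ such that, for some $C,\mu>0$,*
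$$|u-U|\le C(1+|x|)^{d-\mu},\qquad |D^2u|\le C(1+|x|)^{d-2}.$$
*In particular, $u$ has polynomial growth and is not a polynomial.*

The exponent $d$ is given by a linear eigenvalue problem; see (3).

**Corollary 2.** *For $2\le k<n$ and $0\le l<k$, the equation $\sigma_k/\sigma_l=1$ has a smooth non-polynomial solution on $\mathbb R^n$ of polynomial growth with $D^2u\in\Gamma_k$. All smooth entire solutions of (H) are quadratic if and only if $k=n$.*

To see this, apply Theorem 1 in dimension $k+1$ and add dummy variables. The case $k=1$ is classical.

**Corollary 3.** *For $n\ge2$, (SL) has a non-quadratic entire solution of polynomial growth if and only if $|\Theta|\le(n-2)\pi/2$.*

Necessity is Yuan's theorem. For subcritical phases, and for $n=2$, add a quadratic in $x_3,\dots,x_n$ to $\operatorname{Re}(x_1+ix_2)^3$. For the remaining phases take $\pm u$ from Theorem 1.

**Method.** All the equations in Theorem 1 blow down to $\sigma_{n-1}=0$, whose Legendre transform is Laplace's equation. The profile $U$ is the Legendre transform of a harmonic function on an explicit $n$-sheeted branched cover of $\mathbb R^n$ with the symmetry of a regular simplex. We show that, among symmetric solutions, $U$ is attracting under rescaling towards the origin. Iterating this gives entire solutions. Positivity of $U$ on the branch set then gives Hessian bounds, although interior Hessian estimates fail in general for $\sigma_k$ with $k\ge3$.

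Symmetric Dirichlet problems, the operator $S$ below, and the computation of mass by degree and calibration are also used by Li [L], with the symmetry of the cube. Homogeneous multivalued harmonic functions with polyhedral symmetry appear in work of Taubes and Wu [TW].

## 2. Preliminaries

From now on $n\ge3$ and $\Gamma=\Gamma_{n-1}$. A matrix lies in $\Gamma$ exactly when $\lambda_{n-1}>0$ and either $\lambda_n\ge0$ or $\sum1/\lambda_i<0$. Such a matrix has positive trace on every 2-plane, and its norm is at most its trace. Solutions are understood to be smooth with $D^2u\in\Gamma$.

We write each equation in Theorem 1 as $F(D^2u)=1$, where $F$ has the following properties.

* **(F1)** $F\in C^\infty(\Gamma)\cap C(\overline\Gamma)$ is orthogonally invariant, concave and 1-homogeneous. Also $F>0$ and $DF>0$ in $\Gamma$, and $F=0$ on $\partial\Gamma$.
* **(F2)** Near each invertible matrix in $\partial\Gamma$, and for small $\varepsilon>0$, the set $\{F=\varepsilon\}$ is the zero set of $P(\cdot,\varepsilon)$, where $P$ is smooth and $P(\cdot,0)=\sigma_{n-1}$.

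At an invertible matrix in $\partial\Gamma$ we have
$$\partial\sigma_{n-1}/\partial\lambda_i=-\sigma_n/\lambda_i^2>0. \tag{1}$$

For $F=(\sigma_{n-1}/\sigma_l)^{1/(n-1-l)}$, (F1) is standard, and $P=\sigma_{n-1}-\varepsilon^{n-1-l}\sigma_l$.

For (SL), put $\alpha_i=\pi/2-\arctan\lambda_i$. The closed set $\mathcal K=\{\sum\alpha_i\le\pi\}$ is convex [Y]. Strict superadditivity of the tangent gives $\mathcal K\subset\Gamma$. Expanding $\arctan$ at infinity shows that each ray in $\Gamma$ eventually lies in the interior of $\mathcal K$, so it crosses $\partial\mathcal K$ once and transversally. Hence
$$S(A)=\varepsilon\iff A/\varepsilon\in\partial\mathcal K$$
defines an operator $S$ satisfying (F1). It satisfies (F2) with $P=\varepsilon^{-1}\operatorname{Im}\det(A+i\varepsilon I)$.

If $S(D^2u)=\varepsilon$, then $M=\{(y,p)=(\varepsilon x,Du(x))\}$ is special Lagrangian, hence minimal. Since $\sum\arg(\lambda_k+i\varepsilon)=\pi$, its volume form is $-\operatorname{Re}\bigwedge_k(dp_k+i\,dy_k)$.

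Besides standard elliptic theory, Allard's theorem and the mean value inequality on minimal submanifolds, we use four results.

* **(T1)** [T; ITW, Theorem 1.1] If $F$ satisfies (F1), $\varphi\in C^\infty(\partial B_1)$ and $0<\varepsilon\le1$, then $F(D^2u)=\varepsilon$ has a unique solution $u\in C^\infty(\overline B_1)$ with boundary values $\varphi$. Its $C^2(\overline B_1)$ norm is bounded independently of $\varepsilon$.
* **(T2)** [WaY] If $S(D^2u)=\varepsilon$ in $B_r(x)$ with $r\le1$, then $|Du(x)|\le C(n)(r^{-1}\operatorname{osc}u+\varepsilon)$.
* **(T3)** [WY, Proposition 2.1] There is $\tau(n)>0$ such that, if $S(D^2u)=\varepsilon$, then $(\varepsilon^2+\lambda_1^2)^{-\tau}$ is weakly superharmonic on $M$.
* **(T4)** [S, Theorem 1.1] Let $\Phi(A,x)$ be nondecreasing in $A$, with $\Phi(0,x)=0$. Suppose it is uniformly elliptic and bounded in $C^2$ for $|A|\le\delta$. Then any solution of $\Phi(D^2v,x)=0$ in a ball with $\|v\|_\infty$ small enough, in terms of these data, satisfies $|D^2v|\le\delta$ in the concentric half ball.

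By (F1), $F(A+tI)\ge F(A)+tF(I)$ for $t\ge0$, and $\operatorname{tr}DF\ge F(I)$. Suppose $F(D^2u)=\varepsilon$ and $F'(D^2u')=\varepsilon'$ in $B_1$ for two such operators. Adding multiples of $|x|^2-1$ and comparing gives
$$\sup_{B_1}|u-u'|\le\sup_{\partial B_1}|u-u'|+C(\varepsilon+\varepsilon'). \tag{2}$$

## 3. A branched cover and a compactness theorem

Identify $\mathbb R^n$ with $E=\{x\in\mathbb R^{n+1}:x_0+\dots+x_n=0\}$. A vector of $\mathbb R^{n+1}$ will stand for its projection to $E$. "Invariant" and "equivariant" refer to permutations of the coordinates.

The *mirrors* are the hyperplanes $\{x_a=x_b\}$, and the *chambers* are the components of the complement of their union. An equivariant map sends each mirror into itself. Let $Z$ be the codimension two set on which the smallest coordinate occurs at least three times.

Define $\Pi:E\to E$ by reflecting the smallest coordinate across the second smallest. That is, if $\xi_a$ is smallest, replace it by $2\min_{b\ne a}\xi_b-\xi_a$. This map has the following properties.

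1. $\Pi$ is continuous and equivariant. On each closed chamber it is linear with determinant $-1$. Thus $|\Pi\xi|\asymp|\xi|$.
2. $\Pi$ is the identity on $Z$ and a local homeomorphism off $Z$. Indeed, where the smallest coordinate is unique, the defining formula is an involution. Near a point where exactly $\xi_0,\xi_1$ are smallest, $\Pi$ acts on $(s,t)=(\xi_1-\xi_0,\xi_1+\xi_0)$ by $(s,t)\mapsto(-s,t+2|s|)$.
3. Let $m=\min_a p_a$. The preimages of $p$ are the points $\xi^a$ obtained by replacing one coordinate $p_a>m$ by $2m-p_a$, together with $p$ itself if its minimum is repeated.

Let $\Sigma$ be $E$ with the metric pulled back by $\Pi$, and put $\Sigma_r=\Pi^{-1}(B_r)$. Then $\Sigma$ is a metric cone. For $n=3$ its link is a triple cover of $S^2$ branched over the vertices of a regular tetrahedron. The Laplacian of $\Sigma$ is a uniformly elliptic divergence form operator with piecewise constant coefficients. Off $Z$ it is the ordinary Laplacian in the local coordinate $p=\Pi\xi$.

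Define $\beta>0$ and $d$ by
$$\beta(\beta+n-2)=\text{first Dirichlet eigenvalue of }\partial\Sigma_1\cap\{\xi_1>\xi_0\},\qquad d=1+\frac1\beta. \tag{3}$$
The half-space $\{\xi_1>\xi_0\}$ contains the set where $\xi_0$ is strictly smallest. That set is isometric under $\Pi$ to $\{p_0>\min_{b\ge1}p_b\}$, which is strictly larger than a half-space. By domain monotonicity, $\beta<1$ and $d>2$.

An *ordered map* is a bounded, equivariant, weakly harmonic map $X:\Sigma_1\to E$ that sends each closed chamber into itself. It is locally Hölder continuous by De Giorgi's theorem. If $X\not\equiv0$, equivariance and the strong maximum principle give
$$\operatorname{sgn}(X_a-X_b)=\operatorname{sgn}(\xi_a-\xi_b)\quad\text{for all }a,b. \tag{4}$$

A *model sequence* is a sequence of invariant solutions of $S(D^2u_j)=\varepsilon_j\to0$, on uniformly bounded invariant open sets $D_j\ni0$, such that:

* **(a)** $Du_j:D_j\to B_1$ is proper;
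* **(b)** $\deg(Du_j,D_j\cap\mathcal C,p)=\deg(\Pi,\mathcal C,p)$ for every chamber $\mathcal C$ and every $p\in B_1$ off the mirrors;
* **(c)** the volumes of $M_j=\{(\varepsilon_jx,Du_j(x)):x\in D_j\}$ are bounded.

Both degrees in (b) depend only on the chamber of $p$, so it suffices to check (b) for small $p$.

**Proposition 4.** *Every model sequence has a subsequence for which there is an ordered map $X$ with the following properties.*

*(i) In $E\times B_1$, the graphs of $Du_j$ converge as closed sets to $\{(X(\xi),\Pi\xi):\xi\in\Sigma_1\}$. For $t<1$, the volume of $M_j$ over $B_t$ tends to $n|B_t|$.*

*(ii) If $X\not\equiv0$, there are $r,C>0$ such that, for large $j$, we have $B_r\subset D_j$, and $|Du_j|\le\frac12$ and $|D^2u_j|\le C$ on $B_r$.*

*Proof.* **Step 1: mass.** Fix $p^*\in B_1$. Remove from $E$ the mirrors not containing $p^*$, and call the resulting components *cells*. The preimages of $p^*$ under $\Pi$ lie in distinct cells: if $p^*_b$ is minimal, then $\xi^a$ is the only preimage with $\xi_a<\xi_b$.

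Let $B'$ be a small ball about $p^*$ missing the removed mirrors. By equivariance, $Du_j^{-1}(B')$ misses them too. So for each cell $Q$, the map $Du_j:Q\cap Du_j^{-1}(B')\to B'$ is proper. By (b) its degree is $-m_Q$, where $m_Q=\#(Q\cap\Pi^{-1}(p))$ for generic $p\in B'$. Let $M_j^Q$ be the corresponding part of $M_j$.

The volume form equals $-dp_1\wedge\dots\wedge dp_n+d\alpha$ in orthonormal coordinates, where $|\alpha|\le C|y|\le C\varepsilon_j$. Stokes' theorem and (c) give
$$\int_{M_j^Q}\zeta(p)\,d\mathrm{vol}\longrightarrow m_Q\int\zeta\,dp\qquad(\zeta\in C_c^\infty(B')). \tag{5}$$
Since $\sum_Qm_Q=n$, the volume statement follows.

**Step 2: sheets.** Suppose $Q$ contains a preimage $\xi^*\notin Z$ of $p^*$. Then $m_Q=1$. By (5) and Allard's theorem, over a smaller ball $M_j^Q$ is a graph $y=\varepsilon_jX_j(p)$ converging smoothly to $y=0$. The maps $X_j$ are uniformly bounded and harmonic in the induced metrics. Hence a subsequence converges smoothly to a harmonic map.

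Regard $X_j$ as a function of $\xi$ near $\xi^*$. If $\Pi\xi$ is off the mirrors, (b) shows that $X_j(\xi)$ is the unique point in the chamber of $\xi$ at which $Du_j=\Pi\xi$. So these local maps agree on overlaps, are equivariant, and preserve closed chambers.

A diagonal subsequence converges locally on $\Sigma_1\setminus Z$ to a bounded harmonic map $X$. Since $Z$ has zero capacity, $X$ extends to an ordered map.

**Step 3: convergence at every point.** Suppose $x_j\in Q$ and $Du_j(x_j)\to p^*$ along a subsequence. Let $\phi_j\ge0$ be uniformly bounded, locally Lipschitz, subharmonic functions on $M_j$, viewed as functions of $x$. For small $\rho$,
$$\limsup_j\phi_j(x_j)\le\frac1{|B_\rho|}\int_{Q\cap\Pi^{-1}(B_{2\rho}(p^*))}\limsup_j\phi_j(X_j(\xi))\,d\xi. \tag{6}$$
To see this, apply the mean value inequality on $M_j^Q$. By (5), the sheets of Step 2 over a large compact subset of $\Sigma_1\setminus Z$ account for all but an arbitrarily small part of the volume over $B_{2\rho}(p^*)$. Fatou's lemma then gives (6).

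Taking $\phi_j=1$ shows that $Q$ contains a preimage $\xi^*$ of $p^*$. Taking $\phi_j=|x-X(\xi^*)|$ and letting $\rho\to0$ gives $x_j\to X(\xi^*)$. Conversely, each point $(X(\xi),\Pi\xi)$ is a limit of points on the graphs, by Step 2 and continuity. This proves (i).

**Step 4: Hessian bound.** Let $X\not\equiv0$. By (4) and (i), there is $r>0$ such that $|Du_j|\ne\frac12$ on $D_j\cap B_r$ for large $j$. Since $Du_j(0)=0$, properness and connectedness give $B_r\subset\{x\in D_j:|Du_j|<\frac12\}$.

By (i), the image of $X$ contains $B_r$. Since $X(Z)\subset Z$, Sard's theorem gives a point off $Z$ where $D_pX$ is invertible. Near that point, $D^2u_j=(D_pX_j)^{-1}$ is bounded.

Let $\psi_j$ be the positive superharmonic function in (T3). The weak Harnack inequality on the sheets and the connectedness of $\Sigma_1\setminus Z$ now give
$$\liminf_j\psi_j(X_j(\xi))>0\qquad\text{for all }\xi\in\Sigma_1\setminus Z.$$
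Suppose $\psi_j(x_j)\to0$ along a subsequence with $x_j\in B_r$. After passing to a further subsequence, apply (6) to $\phi_j=(1-\psi_j/t)^+$. The left side is 1, while the right side tends to 0 as $t\to0$. This contradiction bounds $\lambda_1$, and hence $D^2u_j$, on $B_r$. ∎

## 4. The homogeneous profile

**Lemma 5.** *There is a model sequence with $D_j\subset B_1$ whose limit $X$ is nonzero.*

*Proof.* Let $v_a\in E$ be the unit vector with $x\cdot v_a=-\kappa x_a$, where $\kappa=\sqrt{(n+1)/n}$. Fix $\frac{n-2}{n-1}<q<1$ and set
$$\Psi(x)=\sum_{a=0}^n|x-sv_a|^q,\qquad s>1.$$
The Hessian eigenvalues of each summand are positive multiples of $(1,\dots,1,q-1)$. Hence $D^2\Psi\in\Gamma$ on $\overline B_1$. Fix $s$ so close to 1 that $\partial_r\Psi(v_a)<0$.

The restriction of $\Psi$ to the unit sphere is $\varphi=\sum_a g(x_a)$, where $g(t)=(1+s^2+2s\kappa t)^{q/2}$. Note that $g'''>0$ and $g''''<0$.

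At a critical point of $\varphi$, we have $g'(x_a)=\ell x_a+\ell'$ for constants $\ell,\ell'$. As $g'$ is strictly convex, the coordinates take exactly two values $t_-<t_+$, and $\ell$ is the mean of $g''$ on $[t_-,t_+]$. If $t_-$ occurs $k$ times, the spherical Hessian $\nabla^2\varphi$ has eigenvalues
$$g''(t_-)-\ell<0\quad(k-1\text{ times}),\qquad g''(t_+)-\ell>0\quad(n-k\text{ times}).$$
The sum of these two numbers is negative, because $g''$ is strictly concave. So the points $v_a$, which have $k=1$, are nondegenerate minima. At each of the finitely many other critical points, $\nabla^2\varphi$ has negative trace on some 2-plane.

Let $u_\varepsilon$ solve $S(D^2u_\varepsilon)=\varepsilon$ with boundary values $\varphi$. It is invariant by uniqueness. Put $\nu=\partial_ru_\varepsilon$ on the sphere.

For small $\varepsilon$, comparison gives $u_\varepsilon\ge\Psi$, so $\nu(v_a)\le-c<0$. The tangential part of $D^2u_\varepsilon$ is $\nabla^2\varphi+\nu I$, so $\nu\ge c>0$ at the other critical points. With the uniform $C^2$ bound in (T1), this gives $|Du_\varepsilon|\ge\rho>0$ on $\partial B_1$, with $\rho$ independent of $\varepsilon$.

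To compute the degrees, define, for $0\le r\le1$ and $|\omega|=1$,
$$Y(r\omega)=r\big(1-r+r\nu(\omega)\big)\omega+r^2\nabla\varphi(\omega).$$
This map is equivariant and equals $Du_\varepsilon$ on the sphere. By the linear homotopy, $Y$ and $Du_\varepsilon$ have the same chamber degrees over $B_\rho$.

The zeros of $Y$ are $0$ and the points $r_0v_a$, where $r_0=(1-\nu(v_a))^{-1}$. We have $DY(0)=I$. The map $DY(r_0v_a)$ is a negative scalar on $v_a$ and a positive scalar on $v_a^\perp$. So a small $p$ on a ray off the mirrors has exactly the following preimages:

* one of sign $+$, in the chamber of $p$;
* for each $a$, one of sign $-$, in the chamber where $x_a$ is smallest and the other coordinates are ordered as in $p$.

The first cancels the one for which $p_a$ is minimal. The remaining $n$ chambers are those containing $\Pi^{-1}(p)$. This verifies (b).

Therefore the functions $u_\varepsilon/\rho$ on $\{|Du_\varepsilon|<\rho\}$ form a model sequence as $\varepsilon\to0$, with (c) following from (T1). Finally, $|Du_\varepsilon(x)|\le C|x|$, so $X\not\equiv0$ by Proposition 4(i). ∎

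**Lemma 6.** *There are $\beta'>\beta$, $C>0$, and a nonzero ordered map $H$, homogeneous of degree $\beta$, such that every ordered map with $|X|\le1$ satisfies*
$$|X(\xi)-cH(\xi)|\le C|\xi|^{\beta'}$$
*for some $c\in[0,C]$. If $\sup_{\Sigma_{1/2}}|X|\ge r>0$, then $c\ge c_0(n,r)>0$.*

*Proof.* The harmonic function $h=X_1-X_0$ is odd across $\{\xi_0=\xi_1\}$ and nonnegative where $\xi_1>\xi_0$. Let $h_1$ be the odd, $\beta$-homogeneous extension of the positive first eigenfunction in (3), normalized in $L^2(\Sigma_1)$.

The first eigenvalue is simple. Separation of variables therefore gives $h=ch_1+h'$, where $c=\int_{\Sigma_1}hh_1$ and the mean square of $h'$ on $\Sigma_t$ is at most $Ct^{2\beta'}$. Here $\beta'$ corresponds to the second eigenvalue. The local boundedness estimate gives $|h'|\le C|\xi|^{\beta'}$.

By equivariance, the same expansion holds for every $X_a-X_b$, with the same $c$. The lower bound for $c$ follows from $hh_1\ge0$ and the interior Hölder estimate.

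Now define $H=c^{-1}\lim_{t\to0}t^{-\beta}X(t\,\cdot)$ using the map from Lemma 5. Each difference $H_a-H_b$ is a permuted copy of $h_1$, so the same $H$ works for every $X$. ∎

We extend $H$ to $E$ by homogeneity.

**Proposition 7.** *The map $H$ is a homeomorphism of $E$. There is an invariant, $d$-homogeneous function $U\in C^{1,1}_{\rm loc}(E)$ with $DU\circ H=\Pi$. Moreover:*

1. *$U$ is a uniform limit on $\overline B_1$ of solutions of $S(D^2u_j)=\varepsilon_j\to0$.*
2. *Off $Z$, $U$ is smooth and $D^2U$ is an invertible matrix in $\partial\Gamma$.*
3. *$U>0$ on $Z\setminus\{0\}$, and $U$ is not a polynomial.*

*Proof.* Take $u_j$ and $X$ from Lemma 5, and $c>0$ from Lemma 6. For $0<t<1$, restrict
$$u_j^t(x)=\frac{u_j(ct^\beta x)}{ct^{1+\beta}}$$
to $\{|Du_j^t|<1\}$. For fixed $t$ this is a model sequence, with limit map $X(t\,\cdot)/(ct^\beta)$ and with volumes tending to $n|B_1|$. As $t\to0$, these limit maps converge uniformly to $H$. A diagonal choice therefore gives a model sequence whose graphs converge to $\{(H\xi,\Pi\xi)\}$.

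By Proposition 4(ii), after subtracting constants a subsequence converges in $C^1$ near 0 to a $C^{1,1}$ function $U$ with $U(0)=0$. By Proposition 4(i), the image of $H$ contains a neighbourhood of 0, and $DU\circ H=\Pi$ near 0. Thus $H$ is onto and $DU$ is homogeneous of degree $1/\beta$. Extend $U$ by homogeneity. Rescaling gives statement 1.

If $H\xi=H\xi'$, then $\Pi\xi=\Pi\xi'$, and by (4) the two points lie in a common closed chamber. Hence $\xi=\xi'$. Since $H$ is proper, it is a homeomorphism, and by (4) it preserves $Z$.

Off $Z$, $H$ is smooth in the coordinate $p$ and has the Lipschitz left inverse $DU$. So $D_pH$ is invertible, $U$ is smooth, and $D^2U=(D_pH)^{-1}$. Statement 1 and the stability of viscosity solutions give $D^2U\in\partial\Gamma$.

For $0\ne\xi\in Z$ we have $\Pi\xi=\xi$. By Euler's identity and (4),
$$d\cdot U(H\xi)=H\xi\cdot\xi=\frac1{n+1}\sum_{a<b}(H_a-H_b)(\xi_a-\xi_b)>0.$$
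In particular, $U(-v_0)>0$. On the other hand, $Hv_0$ is a positive multiple of $v_0$ and $\Pi v_0=-v_0$, so $U(v_0)<0$. Thus $U$ is not even. It is not odd either, because $\overline\Gamma\cap-\overline\Gamma=\{0\}$. So it is not a homogeneous polynomial. ∎

Multiplying $H$ by a positive constant, we arrange that $\max_{\overline B_1}|U|=1$.

## 5. Two estimates near the profile

Fix $F$ satisfying (F1) and (F2). Constants now depend on $n$ and $F$.

**Proposition 8.** *There are $\eta\in(0,\frac12)$, $\gamma>0$ and $K\ge1$ with the following property. Let $u\in C^\infty(\overline B_1)$ be an invariant solution of $F(D^2u)=\varepsilon\le\eta$, with $u(0)=0$ and $|u-U|\le\eta$. Then, for some $c\in[K^{-1},K]$,*
$$|u-cU|\le K\big(|x|^{d+\gamma}+\varepsilon\big)\quad\text{in }B_1. \tag{7}$$

*Proof.* Let $w_j$ solve $S(D^2w_j)=\varepsilon_j\to0$ with $w_j=u$ on $\partial B_1$. By (T1) the $w_j$ are bounded in $C^2$. This bound depends on $u$, and we use it only to obtain compactness and condition (c). A subsequence converges in $C^1$ to a function $w$, and $|w-u|\le C\varepsilon$ by (2).

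For large $j$ we have $|w_j-U|\le C\eta$. Apply (T2), on balls of radius $\sqrt\eta$, to $w_j$ minus the tangent plane of $U$ at the centre. Since $U\in C^{1,1}$, we obtain
$$|Dw_j-DU|\le C\sqrt\eta\quad\text{on }\overline B_{1/2}. \tag{8}$$
Put $2\rho=\min_{\partial B_{1/2}}|DU|>0$, and take $\eta$ so small that $C\sqrt\eta\le\rho/4$.

Deform $Dw_j$ linearly to $DU=\Pi\circ H^{-1}$, and then to $\Pi$ through the maps $\Pi\circ((1-t)H^{-1}+t\,\mathrm{id})$. These homotopies are equivariant. By (8) and (4), they do not vanish on $\partial B_{1/2}$. Hence the functions $w_j/\rho$ on $\{|x|<\frac12,\ |Dw_j|<\rho\}$ form a model sequence. Its limit map satisfies $|X|\le\frac12$ and $Dw\circ X=\rho\Pi$.

By (8), $|Dw|<\rho/2$ on a ball $B_{r_0}$ depending only on $n$. So every $x\in B_{r_0}$ equals $X(\xi)$ for some $\xi\in\Sigma_{1/2}$. Lemma 6 gives
$$x=c'H\xi+O(|\xi|^{\beta'}),\qquad C^{-1}\le c'\le C,$$
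with constants depending only on $n$. In particular, $|x|\asymp|\xi|^\beta$ when $|\xi|\le r_1(n)$.

Since $\rho\Pi\xi=Dw(x)$, (8) ensures that $|\xi|\le r_1$ whenever $|x|\le r_2(n)$, provided $\eta$ is small enough. For such $x$, the bound $|D^2U(z)|\le C|z|^{d-2}$ gives
$$Dw(x)=\rho\,DU(H\xi)=\rho\,(c')^{1-d}DU(x)+O\big(|x|^{d-2+\beta'/\beta}\big).$$
Integrate from 0 and use $|w-u|\le C\varepsilon$. This proves (7) on $B_{r_2}$, with $c=\rho(c')^{1-d}$ and $\gamma=\beta'/\beta-1$. Enlarging $K$ gives it on $B_1$. ∎

The next estimate gains a factor $s^d$, whereas rescaling the Hessian loses only $s^{2-d}$.

**Proposition 9.** *There is $C_0=C_0(n)$ with the following property. For each $s\in(0,\frac12)$ there are $\omega_s,C_s>0$ such that, if $u\in C^\infty(\overline B_1)$ solves $F(D^2u)=\varepsilon\le\omega_s$ and $|u-U|\le\omega_s$, then*
$$\sup_{B_s}\Delta u\le C_s+C_0s^d\sup_{B_1}\Delta u.$$

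*Proof.* Let $2m=\min_{Z\cap\partial B_{1/2}}U>0$. The compact set
$$T=\{|x|\le\tfrac12,\ U\le-s^d\}\cup\{|x|=\tfrac12,\ U\le m\}$$
is disjoint from $Z$. We first show that $\Delta u\le C_s$ on $T$.

Take a small ball $B'$ about a point of $T$. By (1), (F2) and the implicit function theorem, there are solutions $U_\varepsilon$ of $F(D^2U_\varepsilon)=\varepsilon$ in $B'$ that converge to $U$ in $C^{4,1/2}(\overline{B'})$ as $\varepsilon\to0$.

For a symmetric matrix $A$, let $\Phi_\varepsilon(A)$ be the unique $t$ with $A-tI\in\Gamma$ and $F(A-tI)=\varepsilon$. This function is nondecreasing in $A$. By (1) and (F2), it is smooth and elliptic near $D^2U(\overline{B'})$, uniformly for small $\varepsilon$. The difference $v=u-U_\varepsilon$ solves $\Phi_\varepsilon(D^2U_\varepsilon+D^2v)=0$. So (T4) and a finite covering give the claimed bound when $\omega_s$ is small.

Now let $\mathcal L=F^{ij}(D^2u)\partial_{ij}$. Concavity gives $\mathcal L\Delta u\ge0$, and homogeneity gives $\mathcal Lu=\varepsilon$. Thus
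$$\phi=u-\frac{\varepsilon|x|^2}{2F(I)}+3s^d$$
satisfies $\mathcal L\phi\le0$. For small $\omega_s$ we also have $U+2s^d\le\phi\le U+4s^d$.

Let $W=\{|x|<\frac12,\ U>-s^d\}$. Then $\phi>0$ on $\overline W$, and $\phi\ge m$ on $\partial W\setminus T$. The maximum principle gives
$$\Delta u\le C_s+m^{-1}\phi\,\sup_{B_1}\Delta u\quad\text{in }W.$$
Since $B_s\subset W$ and $\phi\le5s^d$ on $B_s$, we may take $C_0=5/m$. ∎

## 6. Proof of Theorem 1

**Step 1: iteration.** Choose $\theta\in(0,\frac12)$ with $K^2\theta^\gamma\le\eta/2$ and $K\theta^{d-2}\le\frac12$. Put
$$\delta=\frac{\eta\theta^d}{2K^2},\qquad\Lambda=K\theta^{2-d}.$$
Suppose $u$ satisfies the hypotheses of Proposition 8 with $\varepsilon\le\delta$. By (7), the function $u'(x)=u(\theta x)/(c\theta^d)$ satisfies
$$|u'-U|\le\eta\ \text{ in }B_1,\qquad F(D^2u')=\varepsilon'\in[2\varepsilon,\Lambda\varepsilon].$$

Fix a smooth invariant $\varphi$ on $\partial B_1$ with $|\varphi-U|\le\eta/4$. Solve $F(D^2u)=\varepsilon_0$ with these boundary values, and set $u^0=u-u(0)$. By (2) and Proposition 7(1), $|u^0-U|\le\eta$ for small $\varepsilon_0$.

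Iterating the rescaling gives $u^0,u^1,\dots$ with right sides $\varepsilon_0,\varepsilon_1,\dots$. Stop at the first $J$ with $\varepsilon_J>\delta$. Then $J\to\infty$ as $\varepsilon_0\to0$. All constants below are independent of $J$.

Put $R_m=\theta^{-m}$ and $e_m=\varepsilon_{J-m}$. The function $\hat u=u^J/\varepsilon_J$, being a rescaling of $u^0$, is defined on $\overline B_{R_J}$. It solves $F(D^2\hat u)=1$, and
$$u^{J-m}(x)=e_mR_m^{-2}\hat u(R_mx),\qquad \delta<e_0\le\Lambda\delta,\qquad 2\le e_{m-1}/e_m\le\Lambda.$$
In particular, $e_m\le CR_m^{-a}$ with $a=\log2/\log(1/\theta)$.

Set
$$N(R)=\max_{\overline B_R}|\hat u|,\qquad \hat u_R(x)=\frac{\hat u(Rx)}{N(R)}.$$
Since $\frac12\le e_mR_m^{-2}N(R_m)\le\frac32$, for $1\le R'\le R\le R_J$ we have
$$N(1)\le C,\qquad N(R)\le C(R/R')^CN(R'),\qquad F(D^2\hat u_R)=\frac{R^2}{N(R)}\le CR^{-a}. \tag{9}$$

**Step 2: closeness at every scale.** Let $1\le m\le J$ and $t=R/R_m\le1$. Applying (7) to $u^{J-m}$ on $B_t$ and normalizing gives
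$$\|\hat u_R-U\|_{L^\infty(B_1)}\le C\big(t^\gamma+R_m^{-a}t^{-d}\big).$$
Put $b=a/(d+\gamma)$ and $\mu=b\gamma$. Take the least $m\in\{1,\dots,J\}$ with $R_m\ge R^{1+b}$, or $m=J$ if there is none. Then $\theta R^{-b}\le t\le\max(R^{-b},R/R_J)$, and so
$$\|\hat u_R-U\|_{L^\infty(B_1)}\le C\big(R^{-\mu}+(R/R_J)^\gamma\big),\qquad1\le R\le R_J. \tag{10}$$

**Step 3: Hessian bound.** Let $h(R)=\sup_{B_1}\Delta\hat u_R$. Since $\varphi$ is fixed, (T1) gives $h(R_J)\le C$. By (9),
$$h(R')\le C(R/R')^Ch(R)\qquad(1\le R'\le R\le R_J). \tag{11}$$

Fix $s\in(0,\frac12)$ with $2C_0s^2\le\frac12$. By (9) and (10), there is $L\ge1/s$ such that, for $L\le R\le R_J/L$, Proposition 9 applies to $\hat u_R$ and $N(sR)\ge\frac12s^dN(R)$. For these $R$,
$$h(sR)=s^2\frac{N(R)}{N(sR)}\sup_{B_s}\Delta\hat u_R\le2s^{2-d}C_s+\tfrac12h(R).$$
Iterate downwards from $R_J/L$, using (11) at the two ends and between consecutive radii. This gives $h\le C$ on $[1,R_J]$, and hence
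$$\sup_{B_R}|D^2\hat u|\le C\,N(R)/R^2. \tag{12}$$

**Step 4: the limit.** By (9) and (12), the functions $\hat u$ are locally bounded in $C^2$. Since $F(D^2\hat u)=1$, their Hessians stay locally in compact subsets of $\Gamma$. By the Evans–Krylov and Schauder estimates, a subsequence converges smoothly, as $J\to\infty$, to an entire solution $u$.

Let $N$ now refer to $u$. Then (12) holds for $u$, and (10) holds without its last term. Taking maxima over $B_t$ in (10) gives
$$N(tR)/N(R)=t^d+O(R^{-\mu})\qquad(\tfrac12\le t\le1).$$
These errors are summable over dyadic radii. Therefore $N(R)=AR^d(1+O(R^{-\mu}))$ for some $A>0$. By (10) and (12), as $|x|\to\infty$,
$$u=AU+O(|x|^{d-\mu}),\qquad D^2u=O(|x|^{d-2}).$$
Replacing $u$ by $\lambda^{-2}u(\lambda x)$ preserves the equation and multiplies $A$ by $\lambda^{d-2}$. So we may take $A=1$. Since its blow-down $U$ is not a polynomial, $u$ is not a polynomial. ∎

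**Remark.** For the critical equation, solutions with growth exponent 2 are quadratic [WY], and Theorem 1 shows that this fails at the finite exponent $d(n)$. We do not prove that $d(n)$ is the smallest exponent at which it fails.
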